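\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\medskip}

\begin{document}

\title{Convergence to equilibrium for equations driven by fractional Brownian motion and Hermite processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the speed of convergence to equilibrium, in total variation, of elliptic differential equations driven by a fractional Brownian motion or by a {\em Hermite process} of any order $q$. For additive noise and a drift that contracts at large distances, the convergence is exponential for every Hurst parameter $H$. The rate previously known in this setting was at best $t^{-1/8+\varepsilon}$ (Hairer (2005)), for Gaussian noise only. For $H>\frac12$, a merely dissipative drift and possibly multiplicative noise, we obtain the rate $\exp(-ct^{(2-2H)/q})$ and we show that its exponent is optimal.
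\end{abstract}

\noindent{\bf 2020 AMS Classification Numbers:} 60H10, 60G22, 60G18, 37A25

\medskip

\noindent{\bf Key words:} fractional Brownian motion, Rosenblatt process, Hermite process, ergodicity, total variation, coupling, random environment.

\section{Introduction}

A dissipative system shaken by a nondegenerate noise is expected to forget its initial state. When the noise is white the system is Markovian, and the classical theory shows that this happens exponentially fast. Much less is known when the noise has memory.

The standard models for such a noise come from the limit theorems of Dobrushin and Major \cite{DM} and Taqqu \cite{Ta}. For $q\geq1$ and $H\in(\frac12,1)$, the {\em Hermite process} of order $q$ is the multiple Wiener-It\^o integral
\begin{equation}\label{herm}
Z_t=c(H,q)\int_{\R^q}\Big(\int_0^t\prod_{j=1}^q(u-y_j)_+^{-\frac12-\frac{1-H}{q}}du\Big)dW_{y_1}\cdots dW_{y_q}.
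\end{equation}
The order $q=1$ gives the fractional Brownian motion (fBm), for which we also allow $H\leq\frac12$. The order $q=2$ gives the non-Gaussian {\em Rosenblatt process}. We consider in $\R^d$ the equation
\begin{equation}\label{sde}
dX_t=b(X_t)dt+\sigma(X_t)dZ_t,
\end{equation}
where $Z$ has $d$ independent coordinates and $\sigma$ is invertible. The drift points inwards at infinity, but it may have any number of wells, saddles or cycles. The problem is to find how fast the law of the solution approaches equilibrium.

For the fBm this question has been studied for twenty years. The closest results are the following.
\begin{itemize}
\item Hairer \cite{Ha} treated additive noise and drifts that contract at large distances. He proved convergence in total variation at the rate $t^{-\beta}$, for every $\beta<\frac18$ if $H>\frac14$, $H\neq\frac12$, and for every $\beta<H(1-2H)$ if $H\leq\frac14$.
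\item For multiplicative noise, uniqueness of the stationary solution is due to Hairer and Ohashi \cite{HO}, and to Hairer and Pillai \cite{HP} in the hypoelliptic case. The rate $t^{-1/8+\varepsilon}$ was reached by Fontbona and Panloup \cite{FP} for $H>\frac12$, under a structural condition on $\sigma$, and by Deya, Panloup and Tindel \cite{DPT} for $H>\frac13$.
\item Faster rates were obtained for drifts that are close to being monotone. Panloup and Richard \cite{PR} found stretched exponential bounds when the drift is nowhere repulsive. Li and Sieber \cite{LS} found exponential bounds when the repulsion is weak enough.
\end{itemize}
To our knowledge it has remained open whether, for a general drift, the polynomial rates belong to the dynamics or only to the proofs. For $q\geq2$ the linear equation is well understood \cite{MT}, but we know of no rate, and of no uniqueness theorem, for general non-monotone drifts.

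We give the following answer. Under the assumptions of \cite{Ha} the convergence is {\em exponential}, for every $H$ and every order $q$ (Theorem \ref{thexp}). If the drift is only dissipative, and also for multiplicative noise when $H>\frac12$, the distance to equilibrium is at most
$$C\exp(-ct^{\nu}),\qquad \nu=\min\Big(1,\frac{2-2H}{q}\Big)$$
(Theorem \ref{thgen}). In this second class the exponent $\nu$ cannot be increased (Theorem \ref{thopt}).

For $q\geq2$ we use a fact that appears in Tudor's study of the Rosenblatt process \cite[Proposition 1]{Tu}, developed for all orders by Pipiras and Taqqu \cite{PT}. The law of (\ref{herm}) depends on its kernel only through a Gram function, which is a power of $|u-v|$. One may therefore use any other factorization of this function. Tudor chose one that lives on a finite interval. We choose one that contains, on each interval $[k,k+1]$, a smooth Gaussian component independent of everything else. Conditionally on the rest of the noise, the solution is a Markov chain in a random environment. Coupling two such chains does not modify the future of the noise. The long waiting times between coupling attempts, which produce the polynomial rates in \cite{Ha}, are then unnecessary.

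Several other ingredients have antecedents. Removing an independent sequence from a stationary Gaussian process is a known device in persistence problems \cite{FF}. Drift and minorization conditions in a random environment are studied in \cite{LR}. The passage from controllability to mixing follows the strategy of \cite{Sh}. The use of a renormalization constant as a control comes from support theorems for singular equations \cite{CF,TW}. The decoupling inequality that we apply to the environment is that of \cite{KLS,CDP}.

The plan is the following. Section 2 contains the representation of the noise and a deviation inequality. In Section 3 we state the hypotheses on (\ref{sde}) and construct a stationary solution. Section 4 gives a minorization for almost every environment. The rate for dissipative drifts is proved in Section 5 and the exponential rate in Section 6. Section 7 deals with optimality.

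\section{On the Hermite process}

Throughout, either $q\geq1$ and $H\in(\frac12,1)$, or $q=1$ and $H\in(0,\frac12]$. We fix $\alpha\in(\frac12,H)$ in the first case and $\alpha\in(0,H)$ in the second, and we put
$$\gamma=\frac{2-2H}{q},\qquad \nu=\min(\gamma,1).$$
Thus $\gamma<1$ exactly when $H>\frac12$. We write $C^\alpha$ for the space of $\alpha$-H\"older functions on $[0,1]$ that vanish at $0$, and $\|\cdot\|_\alpha$ for its norm. The positive constants $c,C$ may change from line to line. The normalization of $Z$ plays no role, since it can be absorbed in $\sigma$.

Let $B$ be a two-sided fBm with parameter $1-\gamma/2$, and let $\eta(f)=-\int f'B$, $f\in C_c^\infty(\R)$, be its derivative. Then
\begin{equation}\label{spec}
\E\,\eta(f)\eta(g)=\langle f,g\rangle_\cH:=c\int_\R\hat f(\lambda)\overline{\hat g(\lambda)}\,|\lambda|^{\gamma-1}d\lambda .
\end{equation}
If $f$ and $g$ have disjoint supports,
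\begin{equation}\label{riesz}
\langle f,g\rangle_\cH=c_\gamma\iint f(u)g(v)|u-v|^{-\gamma}dudv,
\end{equation}
with $c_\gamma=0$ when $\gamma=1$. For $\gamma<1$ this formula holds for all $f,g$, and we scale $B$ so that $c_\gamma=1$.

Define the Hermite polynomials by $\sum_m H_m(x;v)s^m/m!=e^{sx-vs^2/2}$. They satisfy
\begin{equation}\label{add}
H_m(x+y;v+w)=\sum_{j=0}^m\binom mj H_j(y;w)H_{m-j}(x;v).
\end{equation}
Fix a smooth even probability density $\varphi$, supported in $[-1,1]$, with $\hat\varphi\geq0$. For a noise $\zeta$ put $\zeta_\varepsilon=\zeta*\varphi_\varepsilon$, where $\varphi_\varepsilon=\varepsilon^{-1}\varphi(\cdot/\varepsilon)$. The next statement contains a form of the identity in law of \cite{Tu,PT}.

\begin{prop}\label{wick}
Let $m\geq1$ and $\frac12<\alpha<\beta<1$. Let $\zeta$ be a centered stationary Gaussian noise whose covariance kernel $\Gamma$ is continuous outside $0$ and satisfies $|\Gamma(u)|\leq A|u|^{-(2-2\beta)/m}$. Then
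$$V_\varepsilon(t)=\int_0^tH_m\big(\zeta_\varepsilon(u);\E\zeta_\varepsilon(0)^2\big)du$$
converges as $\varepsilon\to0$, in $\alpha$-H\"older norm on bounded intervals and in every $L^p(\Omega)$. The limit $V$ satisfies $\E\|V\|_\alpha\leq CA^{m/2}$.

If $\Gamma(u-v)=\int K(u,y)K(v,y)dy$ with $K\geq0$, then $V$ has the law of the process of multiple integrals $I_m(\int_0^tK(u,\cdot)^{\otimes m}du)$.
\end{prop}

\pf The functions $\Gamma_{\varepsilon,\varepsilon'}=\Gamma*\varphi_\varepsilon*\varphi_{\varepsilon'}$ are bounded by $CA|u|^{-(2-2\beta)/m}$ and converge to $\Gamma$ outside $0$. Moreover
\begin{equation}\label{gram}
\E\big(V_\varepsilon(t)-V_\varepsilon(s)\big)\big(V_{\varepsilon'}(t)-V_{\varepsilon'}(s)\big)
=m!\int_s^t\!\!\int_s^t\Gamma_{\varepsilon,\varepsilon'}(u-v)^mdudv .
\end{equation}
So the increments of $V_\varepsilon$ have $L^2$ norm at most $CA^{m/2}|t-s|^\beta$. By dominated convergence, those of $V_\varepsilon-V_{\varepsilon'}$ tend to $0$ in $L^2$, uniformly on bounded intervals. Interpolation, hypercontractivity and Kolmogorov's criterion give the first part.

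For the second part, realize $\zeta(f)$ as $I_1(\int f(u)K(u,\cdot)du)$. Then $V_\varepsilon$ is the stated multiple integral with $K$ mollified in $u$. Formula (\ref{gram}) stays true when one or both mollifiers are removed, and this identifies the limit. \qed

Let $H>\frac12$. For $1\leq m\leq q$ we apply Proposition \ref{wick} to $\eta$, with $\beta=1-m\gamma/2\geq H$, and we call the limit $Z^m$. The choice $K(u,y)=c(u-y)_+^{-(1+\gamma)/2}$ shows that $Z:=Z^q$ is the Hermite process (\ref{herm}). If $H\leq\frac12$ we put $Z=Z^1=B$. In both cases $Z^0_t=t$. From now on the noise has $d$ independent coordinates, and products are taken coordinate by coordinate.

Let $\mathcal E$ be the space of families $\bz=(z^0,\dots,z^q)$ of elements of $C^\alpha$ with $z^0_t=t$. All our paths lie in the closure of the smooth functions, and we restrict $\mathcal E$ to this closure, so that it is separable. The $k$th {\em block} of the noise is
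$$\bZ_k=\big(Z^m_{k+t}-Z^m_k,\ t\in[0,1]\big)_{0\leq m\leq q}\in\mathcal E .$$
For $u\in C^1([0,1];\R^d)$ we define, by Young integration,
$$(T_u\bz)^m_t=\sum_{j=0}^m\binom mj\int_0^tu_s^j\,dz^{m-j}_s .$$
The map $(u,\bz)\mapsto T_u\bz$ is Lipschitz on bounded sets, and $T_uT_v=T_{u+v}$. Put $v_\varepsilon=\E\eta_\varepsilon(0)^2$ (for one coordinate), and let $\varepsilon\to0$ along a sequence for which the convergence in Proposition \ref{wick} is almost sure. By (\ref{add}), almost surely, for all $0\leq s<t\leq1$ and all $u_\varepsilon\to u$ in $C^1([s,t])$,
\begin{equation}\label{shift}
(T_u\bZ_k)^m_t-(T_u\bZ_k)^m_s=\lim_{\varepsilon\to0}\int_s^tH_m\big(\eta_\varepsilon(k+r)+u_\varepsilon(r);v_\varepsilon\big)dr .
\end{equation}
In particular $u$ may be random in this formula.

We now choose the representation of the noise. The {\em control space} $U$ is $C^1([0,1];\R^d)$ if $H>\frac12$. If $H\leq\frac12$, it is the subspace of functions with integral zero.

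\begin{prop}\label{split}
Let $(e_j)$ be a finite or countable family in $U$. After multiplying each $e_j$ by a small enough positive constant, we have $\sum_j\|e_j\|_{C^1}<\infty$ and the noise can be realized as
\begin{equation}\label{rep}
\eta=R+\sum_{k\geq0}\xi_k(\cdot-k)1_{[k,k+1)},\qquad \xi_k=\sum_jg_{k,j}e_j .
\end{equation}
Here the $g_{k,j}$ are independent standard normal variables, and $R$ is a centered Gaussian noise, independent of them, with
\begin{equation}\label{half}
\tfrac12\|f\|_\cH^2\leq\E R(f)^2\leq\|f\|^2_\cH .
\end{equation}
The variables $\rho_k=T_{-\xi_k}\bZ_k$, $k\geq0$, have the same law, and $\rho_k$ is a function of the restriction of $R$ to $(k,k+1)$.
\end{prop}

\pf Extend $e\in U$ by zero. Then $|\hat e(\lambda)|\leq C/(1+|\lambda|)$, and also $|\hat e(\lambda)|\leq C|\lambda|$ if $\gamma\geq1$. Since $0<\gamma<2$,
$$S(e):=\sup_\lambda\sum_{l\in\mathbb Z}|\hat e(\lambda+2\pi l)|^2|\lambda+2\pi l|^{1-\gamma}<\infty .$$
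Up to a constant factor, the numbers $\int f(u)\cdot e(u-k)du$ are the Fourier coefficients of the $2\pi$-periodization of $\hat f\cdot\overline{\hat e}$. Parseval's identity and the Cauchy-Schwarz inequality give
$$\sum_k\Big(\int f(u)\cdot e(u-k)du\Big)^2\leq CS(e)\|f\|_\cH^2 .$$
Scale the $e_j$ so that $C\sum_jS(e_j)\leq\frac12$ and $\sum_j\|e_j\|_{C^1}<\infty$. The quadratic form
$$\|f\|_\cH^2-\sum_{k\geq0}\sum_j\Big(\int f(u)\cdot e_j(u-k)du\Big)^2$$
is then the variance of a Gaussian noise $R$ satisfying (\ref{half}), and the right side of (\ref{rep}) has the covariance (\ref{spec}).

For $0<s<t<1$ apply (\ref{shift}) with $u_\varepsilon=-\xi_k*\varphi_\varepsilon$. For small $\varepsilon$ the integrand is $H_m(R_\varepsilon(k+r);v_\varepsilon)$, which depends only on $R$ in $(k,k+1)$. By continuity these increments determine $\rho_k$. Finally, the joint law of $\xi_k$ and of $\eta(k+\cdot)$ on $(0,1)$ does not depend on $k$. \qed

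We call $(\rho_k)$ the {\em environment}. It carries all the memory of the noise, and the following lemma is what we need to know about this memory. Let $\mathcal A_k$ be the $\sigma$-field generated by one of three families, in which $f$ runs over $C_c^\infty((k,k+1);\R^d)$:
$$\mbox{(i) the }\eta(f);\qquad\mbox{(ii) the }R(f);\qquad\mbox{(iii) the }\eta(f)\mbox{ with }\textstyle\int f=0 .$$

\begin{lemma}\label{dev}
Let $S\subset\{0,\dots,n-1\}$ and let $G_k\geq0$ be $\mathcal A_k$-measurable, with $\E e^{G_k}\leq e^\delta$. Then
$$\PP\Big(\sum_{k\in S}G_k\geq2\delta|S|\Big)\leq e^{-\delta|S|/p},$$
where $p=Cn^{1-\nu}$ in the cases (i) and (ii), and $p=C$ in the case (iii).
\end{lemma}

\pf Let $f_k$ be supported in $(k,k+1)$. A function $g\in C^1([k,k+1])$ has a compactly supported extension with $\int|\hat g|^2|\lambda|^{1-\gamma}d\lambda\leq C\|g\|^2_{C^1}$, because $|1-\gamma|<1$. Hence
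\begin{equation}\label{dual}
\Big|\int f_kg\Big|\leq C\|f_k\|_\cH\|g\|_{C^1([k,k+1])}.
\end{equation}
Let $|k-l|\geq2$ and $g(u)=\int f_l(v)|u-v|^{-\gamma}dv$. By (\ref{dual}) for $f_l$, on $[k,k+1]$ we have
$$|g|\leq C|k-l|^{-\gamma}\|f_l\|_\cH,\qquad |g'|\leq C|k-l|^{-\gamma-1}\|f_l\|_\cH .$$
Now (\ref{riesz}) and (\ref{dual}) give
$$|\langle f_k,f_l\rangle_\cH|\leq C|c_\gamma|\,|k-l|^{-\gamma}\|f_k\|_\cH\|f_l\|_\cH .$$
If $\int f_k=0$ we can replace $g$ by $g-g(k)$, and the exponent becomes $-\gamma-1$. For $|k-l|\leq1$ we use the Cauchy-Schwarz inequality. Summing over $k$ and $l$, and using (\ref{half}) in the case (ii), we obtain
\begin{equation}\label{block}
\mathrm{Var}\Big(\sum_{k<n}Y_k\Big)\leq p\sum_{k<n}\mathrm{Var}(Y_k)
\end{equation}
whenever each $Y_k$ belongs to the family that generates $\mathcal A_k$.

By \cite{CDP}, (\ref{block}) implies
\begin{equation}\label{holder}
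\E\prod_kF_k^{1/p}\leq\prod_k(\E F_k)^{1/p}
\end{equation}
for nonnegative $\mathcal A_k$-measurable $F_k$. We recall the reason. By approximation, assume that $F_k$ is a function, bounded above and away from $0$, of a finite vector $Y_k$ of generators. Let $Y(t)$ be a Brownian motion with $Y(1)=(Y_k)_k$, and let $M_k(t)$ be the martingale with terminal value $F_k$. Then $dM_k=M_k\,a_k\cdot dY_k$ for some adapted $a_k$. By It\^o's formula and (\ref{block}), $\prod_kM_k^{1/p}$ has nonpositive drift, which is (\ref{holder}).

The lemma follows from (\ref{holder}), with $F_k=e^{G_k}$ for $k\in S$, and Markov's inequality. \qed

\section{Pathwise equations and stationary solutions}

We consider three sets of hypotheses, in which $c_0,C_0,p_0$ are positive constants.
\begin{description}
\item[(A)] The matrix $\sigma$ is constant and invertible, $b$ is locally Lipschitz, and
$$\langle b(x+y),x\rangle\leq C_0(1+|y|)^{p_0}-c_0|x|^2\quad\mbox{for all }x,y.$$
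\item[(M)] $H>\frac12$, the function $\sigma$ is of class $C_b^2$, every $\sigma(x)$ is invertible, $b$ is globally Lipschitz, and $\langle b(x),x\rangle\leq C_0-c_0|x|^2$.
\item[(C)] The matrix $\sigma$ is constant and invertible, and
$$\langle b(x)-b(y),x-y\rangle\leq C_0-c_0|x-y|^2\quad\mbox{for all }x,y.$$
If $H>\frac12$, $b$ is globally Lipschitz. If $H\leq\frac12$, $b$ is locally Lipschitz with polynomial growth.
\end{description}
Hypothesis (C) covers the setting of \cite{Ha}, and it implies (A). It puts no restriction on the shape of $b$ in a bounded region. The double well $b(x)=x-|x|^2x$ satisfies (A) for every $H$. Under (M), the integral in (\ref{sde}) is a Young integral.

\begin{lemma}\label{ode}
Assume (A) or (M). For $x\in\R^d$ and $z\in C^\alpha$, the equation $dx_t=b(x_t)dt+\sigma(x_t)dz_t$, $x_0=x$, has a unique solution on $[0,1]$. It is a Lipschitz function of $(x,z)$ on bounded sets, and there are $a,r,C>0$ such that
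\begin{equation}\label{lyap}
|x_t|\leq e^{-2at}|x|+C(1+\|z\|_\alpha)^r,\qquad t\in[0,1].
\end{equation}
\end{lemma}

\pf Under (A), $y=x_\cdot-\sigma z$ solves $y'=b(y+\sigma z)$, so
$$\frac{d}{dt}|y|^2\leq2C_0(1+|\sigma z|)^{p_0}-2c_0|y|^2 .$$
All the assertions follow from Gronwall's lemma.

Under (M), existence, uniqueness and the Lipschitz property are classical facts on Young equations (see \cite{NR,FV}). We prove (\ref{lyap}). Let $\Lambda=1+\|z\|_\alpha$ and consider an interval $[s,s+\tau]$ with $\Lambda\tau^\alpha\leq\varepsilon_0$. Let $[x]$ be the H\"older seminorm of the solution on this interval. Young's inequality gives
$$[x]\leq C\tau^{1-\alpha}\big(1+|x_s|+\tau^\alpha[x]\big)+C\Lambda\big(1+\tau^\alpha[x]\big).$$
For small $\varepsilon_0$ we get $[x]\leq C(\Lambda+\tau^{1-\alpha}|x_s|)$. Therefore $N_t=\int_s^t\sigma(x)dz$ satisfies
$$\sup|N|\leq C\Lambda\tau^\alpha(1+\tau^\alpha[x])\leq C\varepsilon_0(1+\tau|x_s|).$$
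The path $y=x_\cdot-N$ solves $y'=b(y+N)$. Since $b$ is Lipschitz, $\frac d{dt}|y|^2\leq C(1+|N|^2)-c_0|y|^2$. Hence, for small $\varepsilon_0$,
$$|x_{s+\tau}|\leq(e^{-c_0\tau/2}+C\varepsilon_0\tau)|x_s|+C\leq e^{-c_0\tau/4}|x_s|+C .$$
It remains to cut $[0,t]$ into $\lceil(\Lambda/\varepsilon_0)^{1/\alpha}\rceil$ equal pieces. \qed

We write $\Phi(x,z)=x_1$. As in \cite{Ha}, the initial condition may depend on the past of the noise.

\begin{definition}
A {\em solution} is a process $(X_t)_{t\geq0}$ satisfying (\ref{sde}) such that $X_0$ is conditionally independent of $B$ given $(B_s)_{s\leq0}$. It is {\em stationary} if the law of $\big(X_t,(B_{t+s}-B_t)_{s\leq0}\big)$ does not depend on $t$. For two solutions we put
$$\Delta_t(X,Y)=\big\|\Law\big((X_{t+s})_{s\geq0}\big)-\Law\big((Y_{t+s})_{s\geq0}\big)\big\|_{TV},$$
where $\|\mu-\mu'\|_{TV}=\sup_A|\mu(A)-\mu'(A)|$.
\end{definition}

\begin{prop}\label{exist}
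Under (A) or (M) there is a stationary solution $\bar X$ with $\E|\bar X_0|<\infty$.
\end{prop}

\pf This is the Krylov-Bogoliubov argument. Start from $X_0=0$ and let $\mu_t$ be the law of the Markov process $\big(X_t,(B_{t+s}-B_t)_{s\leq0}\big)$. By (\ref{lyap}), $\sup_t\E|X_t|<\infty$. The second marginal of $\mu_t$ is fixed, so the averages $T^{-1}\int_0^T\mu_tdt$ are tight. For the same reason and by Lusin's theorem, their weak convergence along a subsequence extends to bounded test functions that are continuous in $x$ and only measurable in the noise. The transition operators preserve this class of functions, by Lemma \ref{ode}. Every limit point is thus invariant, and it has a finite first moment. \qed

Since all our statements concern laws, we can realize two solutions $X,Y$ with the same noise (\ref{rep}). We take $X_0,Y_0$ to be functions of the past of the noise and of an independent uniform variable. The past is a function of $R$, so the $\xi_k$ are independent of
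$$\mathcal G=\sigma(R,X_0,Y_0).$$
Moreover $\bZ_k=T_{\xi_k}\rho_k$, which gives
$$X_{k+1}=F_{\rho_k}(X_k,\xi_k),\qquad F_\rho(x,u):=\Phi\big(x,(T_u\rho)^q\big).$$
Given $\mathcal G$, the sequence $(X_k)$ is therefore a Markov chain with transition kernels $P_{\rho_k}$, where $P_\rho(x,\cdot)$ is the law of $F_\rho(x,\xi_0)$.

The path after time $n$ is a function of $X_n$ and $(\rho_k,\xi_k)_{k\geq n}$. Given $\mathcal G$, its law is the image of the law of $X_n$ by a kernel, and this kernel is the same for $X$ and $Y$. Consequently, for every coupling $(\tilde X_k,\tilde Y_k)$ of the two conditional chains,
\begin{equation}\label{couple}
\Delta_t(X,Y)\leq\PP(\tilde X_n\neq\tilde Y_n),\qquad t\geq n .
\end{equation}

\section{The relation between controllability and minorization}

In this section and the next, the family $(e_j)$ of Proposition \ref{split} spans a dense subspace of $U$. We write $\xi=\sum_jg_je_j$ for $\xi_0$, and $\mathcal B_L$ for the closed ball of radius $L$ centered at $0$ in $\R^d$. We shall use twice the following fact. If a map $\Psi$ from a subset of $\R^d$ to $\R^d$ is $\Lambda$-Lipschitz and its image contains $D$, then
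\begin{equation}\label{lip}
\Leb(\Psi^{-1}A)\geq\Lambda^{-d}\,\Leb(A\cap D)\quad\mbox{for every Borel set }A.
\end{equation}

\begin{lemma}\label{brouwer}
Let $F:\R^d\times U\to\R^d$ be Lipschitz on bounded sets and let $x\in\R^d$. Suppose that there are $L>2$ and a continuous map $\theta\mapsto u_\theta$ from $\mathcal B_L$ to $U$ with
\begin{equation}\label{ctrl}
|F(x,u_\theta)-\theta|\leq L-2,\qquad\theta\in\mathcal B_L .
\end{equation}
Then there is $c>0$ such that $\PP(F(x',\xi)\in A)\geq c\,\Leb(A\cap\mathcal B_1)$ for all Borel sets $A$ and all $x'$ in a neighborhood of $x$.
\end{lemma}

\pf With a partition of unity on $\mathcal B_L$ we approximate $u_\theta$ uniformly by a finite sum $\sum_{j\leq J}a_j(\theta)e_j$ with Lipschitz coefficients. We can thus assume that $u_\theta$ has this form and that (\ref{ctrl}) holds with $L-\frac32$.

Choose $r>0$ so small that, for $|x'-x|\leq r$ and $\|v\|_{C^1}\leq r$, the map $\Psi(\theta)=F(x',v+u_\theta)$ satisfies $|\Psi(\theta)-\theta|\leq L-1$. These maps have a common Lipschitz constant $\Lambda$. For $y\in\mathcal B_1$, the map $\theta\mapsto\theta-\Psi(\theta)+y$ sends $\mathcal B_L$ into itself. By Brouwer's theorem $\Psi(\mathcal B_L)\supset\mathcal B_1$.

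The event $E=\{\|\xi\|_{C^1}\leq r,\ \max_{j\leq J}|g_j|\leq1\}$ has positive probability. Translating $(g_j)_{j\leq J}$ by $a(\theta)$, we get for each $\theta$
\begin{align*}
\PP(F(x',\xi)\in A)&=\E\Big[1_A(F(x',\xi+u_\theta))\,e^{-\sum_ja_j(\theta)g_j-|a(\theta)|^2/2}\Big]\\
&\geq c\,\PP\big(E,\ F(x',\xi+u_\theta)\in A\big).
\end{align*}
We integrate over $\theta\in\mathcal B_L$ and apply (\ref{lip}) with $v=\xi$. \qed

To verify (\ref{ctrl}) we have to steer the Hermite process. For even $q$ a large control only pushes it upwards, since the leading term of $(T_u\rho)^q$ is $\int u^q$. The other direction is supplied by the renormalization constant, once the low frequencies of the noise have been cancelled.

\begin{lemma}\label{steer}
Let $H>\frac12$. Almost surely there are $u_N\in U$ and numbers $s_N\to\infty$, indexed by $N=2,4,8,\dots$, such that
$$\Big\|(T_{u_N+s_Nw}\,\rho_0)^q-s_N^q\int_0^\cdot H_q(w_t;1)dt\Big\|_\alpha\longrightarrow0,$$
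uniformly for $w$ in bounded subsets of $U$.
\end{lemma}

\pf We work with one coordinate. Put $\zeta^N=\eta-\eta_{1/N}$ and $u_N=\xi_0-\eta_{1/N}$, so that $T_{u_N+u}\rho_0=T_{u-\eta_{1/N}}\bZ_0$.

The covariance kernel of $\zeta^N$ is $N^\gamma\Gamma(N\cdot)$, where $\Gamma=\kappa-2\kappa*\varphi+\kappa*\varphi*\varphi$ and $\kappa(t)=|t|^{-\gamma}$. By the mean value theorem, $|\Gamma(t)|\leq C\min(|t|^{-\gamma},|t|^{-\gamma-1})$. Fix $\beta\in(\alpha,H)$. For $1\leq m\leq q$ the number $\gamma_m=(2-2\beta)/m$ lies in $[\gamma,1]$, so
$$|N^\gamma\Gamma(Nt)|\leq CN^{\gamma-\gamma_m}|t|^{-\gamma_m}.$$
Proposition \ref{wick} associates with $\zeta^N$ and $m$ a process $V_N^m$ such that
\begin{equation}\label{small}
\E\|V^m_N\|_\alpha\leq CN^{m\gamma/2+\beta-1}.
\end{equation}
We put $V_N^0(t)=t$. By (\ref{spec}), as $\varepsilon\to0$,
$$v_\varepsilon-\E\zeta^N_\varepsilon(0)^2\longrightarrow s_N^2:=c\int\big(1-(1-\hat\varphi(\lambda/N))^2\big)|\lambda|^{\gamma-1}d\lambda=s_1^2N^\gamma,$$
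and $s_1>0$ because $0\leq\hat\varphi\leq1$.

Now use (\ref{shift}) with $u_\varepsilon=s_Nw-\eta_{1/N}*\varphi_\varepsilon$. The integrand is $H_q(\zeta^N_\varepsilon+s_Nw;v_\varepsilon)$. We expand it by (\ref{add}) and pass to the limit along a subsequence. Almost surely, for all $w\in U$,
$$(T_{u_N+s_Nw}\,\rho_0)^q=\sum_{j=0}^q\binom qjs_N^j\int_0^\cdot H_j(w_t;1)\,dV_N^{q-j}(t).$$
For $w$ in a bounded set, a term with $j<q$ has norm at most $Cs_N^j\|V_N^{q-j}\|_\alpha$. By (\ref{small}) and $q\gamma/2=1-H$, the expectation of this quantity is $O(N^{\beta-H})$. It therefore tends to $0$ almost surely along the dyadic integers. \qed

\begin{prop}\label{doeblin}
Assume (A) or (M). For every $M>0$ the quantity
$$\delta_M(\rho)=1-\sup_{|x|,|y|\leq M}\|P_\rho(x,\cdot)-P_\rho(y,\cdot)\|_{TV}$$
satisfies $\delta_M(\rho_0)>0$ almost surely.
\end{prop}

\pf By Lemma \ref{brouwer} and the compactness of $\mathcal B_M$, it suffices to show that, almost surely, $F=F_{\rho_0}$ satisfies (\ref{ctrl}) at every $x$.

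\medskip
{\bf The case $H>\frac12$.} Take $L=3$ and $y_t=(1-t)x+t\theta$. The driver $f_\theta$ with derivative $\sigma(y_t)^{-1}(\theta-x-b(y_t))$ satisfies $\Phi(x,f_\theta)=\theta$. Approximating this derivative uniformly by a polynomial in $(t,\theta)$, we obtain a smooth family, still denoted by $f_\theta$, with $|\Phi(x,f_\theta)-\theta|\leq\frac12$ on $\mathcal B_3$.

The roots of $H_q(\cdot;1)$ are real and simple. Let $\psi$ be a smooth inverse of this polynomial near one of them, and put $w_{N,\theta}=\psi(s_N^{-q}f_\theta')$. For large $N$ these functions are well defined, continuous in $\theta$ and uniformly bounded in $C^1$. On the event of Lemma \ref{steer},
$$(T_{u_N+s_Nw_{N,\theta}}\,\rho_0)^q\longrightarrow f_\theta\quad\mbox{in }C^\alpha,\mbox{ uniformly in }\theta .$$
Thus $u_\theta=u_N+s_Nw_{N,\theta}$ satisfies (\ref{ctrl}) for large $N$.

\medskip
{\bf The case $H\leq\frac12$.} Here (A) holds and the controls must have integral zero. We displace the solution, let it relax, and undo the displacement. Let $z=\rho_0^1$. By (\ref{lyap}) we can choose $L$ so large that $|\Phi(x-\theta,z)|\leq L-3$ on $\mathcal B_L$.

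Take $\chi_n\in C_c^\infty((0,1))$ with $0\leq\chi_n\leq1$ and $\chi_n\to1$ in $L^1$, and put $u_\theta=-\sigma^{-1}\theta\chi_n'$. Then $F(x,u_\theta)=y_1+\sigma z_1$, where
$$y'=b(y+\sigma z-\theta\chi_n),\qquad y_0=x .$$
By (A) these paths are bounded uniformly in $n$ and $\theta\in\mathcal B_L$. By Gronwall's lemma they converge uniformly to the solution with $\chi_n$ replaced by $1$. Hence $F(x,u_\theta)\to\theta+\Phi(x-\theta,z)$ uniformly on $\mathcal B_L$, and (\ref{ctrl}) holds for large $n$. \qed

\section{The rate for dissipative drifts}

\begin{theorem}\label{thgen}
Assume (A) or (M), and let $\nu=\min(1,(2-2H)/q)$. There are $c,C>0$ such that any two solutions of (\ref{sde}) satisfy, for all $t\geq0$,
\begin{equation}\label{rate}
\Delta_t(X,Y)\leq Ce^{-ct^\nu}+\PP(|X_0|>e^{ct})+\PP(|Y_0|>e^{ct}).
\end{equation}
In particular the paths of all stationary solutions have the same law. If $X_0$ has a finite moment of some positive order, then $\Delta_t(X,\bar X)\leq C'e^{-c't^\nu}$.
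\end{theorem}

\pf Let $n=\lfloor t\rfloor$. We can assume $n\geq16$.

We first count the times spent far from the origin. By (\ref{lyap}),
$$|X_{k+1}|\leq\max(e^{-a}|X_k|,G_k),\qquad G_k=C(1+\|\bZ_k^q\|_\alpha)^r,$$
and therefore
$$|X_k|\leq\max\Big(e^{-ak}|X_0|,\ \max_{j<k}e^{-a(k-1-j)}G_j\Big).$$
Let $M\geq1$ and $N_j=\lceil a^{-1}\log^+(G_j/M)\rceil$. If $|X_0|\leq e^{an/16}$, the number of $k<n$ with $|X_k|>M$ is at most $n/8+\sum_{j<n}N_j$. Since $G_0$ has all its moments, $\E e^{N_0}\to1$ as $M\to\infty$. We fix $M$ with $\E e^{N_0}\leq e^{1/16}$. Lemma \ref{dev}(i) gives
\begin{equation}\label{visits}
\PP\big(|X_0|\leq e^{an/16},\ \#\{k<n:|X_k|>M\}>n/4\big)\leq e^{-cn^\nu}.
\end{equation}
The same holds for $Y$.

Next we count the unfavorable environments. The function $\delta_M$ is an infimum of a jointly Borel function, so it is universally measurable. By Proposition \ref{doeblin} there are $\delta\in(0,1)$ and a Borel set $\mathcal D\subset\{\delta_M\geq\delta\}$ such that $\E\exp(1_{\{\rho_0\notin\mathcal D\}})\leq e^{1/16}$. Proposition \ref{split} and Lemma \ref{dev}(ii) give
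\begin{equation}\label{envir}
\PP\big(\#\{k<n:\rho_k\notin\mathcal D\}>n/4\big)\leq e^{-cn^\nu}.
\end{equation}

Given $\mathcal G$, we start from $(X_0,Y_0)$ and draw $(\tilde X_{k+1},\tilde Y_{k+1})$ from a maximal coupling of $P_{\rho_k}(\tilde X_k,\cdot)$ and $P_{\rho_k}(\tilde Y_k,\cdot)$. The two chains stay together once they have met. Each of them has the law of the corresponding solution at integer times, so (\ref{visits}) applies to both.

Call $k$ {\em good} if $|\tilde X_k|\leq M$, $|\tilde Y_k|\leq M$ and $\rho_k\in\mathcal D$. Let $S_k$ be the number of good times strictly before $k$. At a good time the chains meet in one step with conditional probability at least $\delta$. Hence $1_{\{\tilde X_k\neq\tilde Y_k\}}(1-\delta)^{-S_k}$ is a supermartingale, and
$$\PP(\tilde X_n\neq\tilde Y_n,\ S_n\geq n/4)\leq(1-\delta)^{n/4}.$$
By (\ref{visits}) and (\ref{envir}),
$$\PP(S_n<n/4)\leq3e^{-cn^\nu}+\PP(|X_0|>e^{an/16})+\PP(|Y_0|>e^{an/16}).$$
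Now (\ref{couple}) gives (\ref{rate}).

For two stationary solutions $\Delta_t$ does not depend on $t$, so it vanishes. The last assertion follows from Proposition \ref{exist} and Markov's inequality. \qed

\section{The exponential rate}

For $H>\frac12$, the loss in Theorem \ref{thgen} comes from the local mean of the noise, which can stay large for a long time. Under (C) we construct a coupling that is insensitive to this mean.

\begin{theorem}\label{thexp}
Assume (C). For every $q$ and $H$, the conclusions of Theorem \ref{thgen} hold with $\nu$ replaced by $1$. In particular $\Delta_t(X,\bar X)\leq Ce^{-ct}$ whenever $X_0$ has a finite moment of some positive order.
\end{theorem}

\pf For $H\leq\frac12$ this is contained in Theorem \ref{thgen}, so let $H>\frac12$. By selfsimilarity, $X_{\tau t}$ solves an equation of the same type with coefficients $\tau b$ and $\tau^H\sigma$. We can thus assume that the Lipschitz constant $\ell$ of $b$ satisfies
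\begin{equation}\label{short}
2\|\sigma\|\|\sigma^{-1}\|(e^\ell-1)\leq\tfrac12 .
\end{equation}
A step in which both chains receive the same noise is called {\em synchronous}. By (C), after $m$ synchronous steps an initial distance $r$ is replaced by at most
\begin{equation}\label{sync}
\big(e^{-2c_0m}r^2+C_0/c_0\big)^{1/2},
\end{equation}
whatever the noise. We put $D=(1+C_0/c_0)^{1/2}$.

\medskip
{\bf Step 1: removal of the local mean.} We apply Proposition \ref{split} to the $d$ constant functions given by the canonical basis of $\R^d$. Each $\xi_k$ is now a Gaussian vector with independent nondegenerate coordinates. Fix $\chi\in C_c^\infty((0,1))$ with integral $1$, and put
$$\chi_k=\chi(\cdot-k),\qquad K_k=R(\chi_k)\in\R^d,\qquad\rho_k^\circ=T_{-K_k}\rho_k .$$
Both $K_k$ and $\rho^\circ_k$ are $\mathcal G$-measurable. Since $\eta(\chi_k)=K_k+\xi_k$, we also have $\rho_k^\circ=T_{-\eta(\chi_k)}\bZ_k$. By (\ref{shift}), $\rho_k^\circ$ is a function of the variables $\eta_\varepsilon(k+r)-\eta(\chi_k)$, $\varepsilon<r<1-\varepsilon$. It is therefore measurable for the $\sigma$-field (iii) of Lemma \ref{dev}.

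Call the block $k$ {\em good} if all the components of $\rho_k^\circ$ are bounded by $A$ on $[0,1]$. We fix $A$ so large that $\E\exp(1_{\{k\text{ not good}\}})\leq e^{1/4}$.

The driving path on the block $k$ is $z(y)$, with $y=K_k+\xi_k$ and
$$z_t(y)=\sum_{j=0}^q\binom qjy^j(\rho^\circ_k)_t^{q-j}.$$
Its $i$th coordinate $z_{i,t}$ depends on $y_i$ only. There is $A'\geq1$, depending only on $A$ and $q$, such that on a good block
\begin{equation}\label{deriv}
\partial_{y_i}z_{i,t}=qy_i^{q-1}(t+r_{i,t}),\qquad|r_{i,t}|\leq\tfrac13\quad\mbox{whenever }|y_i|\geq A' .
\end{equation}

\medskip
{\bf Step 2: a decomposition into cubes.} Fix a good block, write $K=K_k$, and put
$$D'=e^\ell\|\sigma^{-1}\|D,\qquad\Lambda=4(1+D').$$
Let $J_i=K_i+[A',A'+2\Lambda]$ if $K_i\geq0$, and $J_i=K_i-[A',A'+2\Lambda]$ otherwise. On $J_i$ we have $|y_i|\geq A'$, and the conditional density of $y_i$ is bounded below by a constant that does not depend on $K$.

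By (\ref{deriv}), the total increment $w_i=z_{i,1}(y_i)$ defines a diffeomorphism from $J_i$ onto an interval $I_i$ of length at least $\Lambda$. The ratio between the largest and the smallest modulus of its derivative is at most $2(1+2\Lambda)^{q-1}$. Hence the law of $w_i$, restricted to the event $\{y_i\in J_i\}$, has a density at least $c/|I_i|$ on $I_i$. Moreover, at least half of $I_i$ is covered by disjoint subintervals of length $\Lambda$.

The products of these subintervals are cubes $Q$ of side $\Lambda$. Let $\mu_Q$ be the law of $y\in\prod_iJ_i$ when $w$ is uniform on $Q$. We have shown that the conditional law of $y$ can be written as
\begin{equation}\label{mixture}
\delta_1\cdot(\mbox{average of the }\mu_Q)+(1-\delta_1)\mu',
\end{equation}
where $\mu'$ is a probability and $\delta_1\in(0,1)$ is the same for all good blocks. On a cube we regard the path as a function $z[w]$ of $w$. By (\ref{deriv}),
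\begin{equation}\label{two}
\sup_t|z_t[w]-z_t[w']|\leq2|w-w'| .
\end{equation}

\medskip
{\bf Step 3: one attempt.} Let $|x-x'|\leq D$ and fix a cube $Q$ with center $w_0$. Write
$$\sigma^{-1}\Phi(x,z[w])=w+E_x(w),\qquad E_x(w)=\sigma^{-1}\Big(x+\int_0^1b(x_t)dt\Big).$$
By (\ref{two}) and Gronwall's lemma, the solutions with data $(x,w)$ and $(x',w')$ differ at time $t$ by at most $e^{\ell t}(|x-x'|+2\|\sigma\||w-w'|)$. With (\ref{short}) this yields
\begin{equation}\label{contr}
|E_x(w)-E_{x'}(w')|\leq e^\ell\|\sigma^{-1}\||x-x'|+\tfrac12|w-w'| .
\end{equation}
Let $v$ be within distance $1$ of $w_0+E_x(w_0)$. By (\ref{contr}), the map $w\mapsto v-E_{x'}(w)$ is a contraction of the ball with center $w_0$ and radius $\Lambda/2$ into itself. The same is true with $x$ in place of $x'$. So the images of $Q$ under the two $\frac32$-Lipschitz maps $w+E_x(w)$ and $w+E_{x'}(w)$ contain a common unit ball.

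By (\ref{lip}), under $\mu_Q$ the laws of the two endpoints have a common part of mass at least $\delta_2=(2/(3\Lambda))^d\Leb(\mathcal B_1)$. By (\ref{contr}), any two endpoints obtained from the same cube are at distance at most $\|\sigma\|(D'+\frac32\sqrt d\,\Lambda)$.

An {\em attempt} is the following coupling. We select the same component of (\ref{mixture}) for both chains. If it is $\mu'$, we use the same $y$. If it is some $\mu_Q$, we couple the endpoints maximally. The chains meet with probability at least $\delta_1\delta_2$. In every case their new distance is bounded by a constant $D''$. These constants do not depend on $K$.

\medskip
{\bf Step 4: conclusion.} Choose $m\geq2$ with $e^{-c_0(m-1)}D''\leq1$. Let $n=\lfloor t\rfloor$ be large, and let $S$ be the set of times $\lceil n/2\rceil+jm$, $j\geq0$, that are smaller than $n$. At a time $k\in S$ we make an attempt if the block is good and $0<|\tilde X_k-\tilde Y_k|\leq D$. All other steps are synchronous.

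Suppose that $|X_0-Y_0|\leq e^{c_0n/2}$. By (\ref{sync}), the distance is then at most $D$ at every time in $S$. By Lemma \ref{dev}(iii), at least half of these times correspond to good blocks, except with probability $e^{-c|S|}$. Therefore
$$\PP(\tilde X_n\neq\tilde Y_n)\leq\PP\big(|X_0-Y_0|>e^{c_0n/2}\big)+e^{-c|S|}+(1-\delta_1\delta_2)^{|S|/2}.$$
Since $|S|\geq n/(4m)$, the theorem follows from (\ref{couple}). \qed

\begin{remark}
Theorem \ref{thexp} concerns the loss of the initial condition. It is compatible with long memory in the stationary solution itself, whose correlations decay polynomially already for a linear drift \cite{CKM}.
\end{remark}

\section{On the optimality of the exponents}

Take $q=1$, $b(x)=-x$ and $\sigma=I$. At time $t$, the solutions started from $x$ and from $0$ are Gaussian with the same bounded covariance, and their means differ by $e^{-t}x$. So no rate faster than exponential is possible in Theorem \ref{thexp}, or in Theorem \ref{thgen} for $H\leq\frac12$.

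For $H>\frac12$ we consider in $\R^2$ the coefficients $\sigma=I$ and
\begin{equation}\label{ex}
b(x)=\Big(-x_1,\ -x_2+\max\big(-x_1^+,\min(2x_2,x_1^+)\big)\Big).
\end{equation}
This drift is globally Lipschitz and $\langle b(x),x\rangle\leq-|x|^2/2$, so (A) and (M) both hold. As long as the first coordinate is large, the second one moves in a deep double well.

\begin{theorem}\label{thopt}
Let $q\geq1$ and $H\in(\frac12,1)$. There is $a>0$ such that the solutions $X^\pm$ of (\ref{sde}) with the coefficients (\ref{ex}), started from $(0,\pm a)$, satisfy
$$\|\Law(X_t^+)-\Law(X_t^-)\|_{TV}=\exp\big(-t^{(2-2H)/q+o(1)}\big),\qquad t\to\infty .$$
\end{theorem}

\pf The upper bound is Theorem \ref{thgen}. For the lower bound fix $\varepsilon>0$ and put $K=t^\varepsilon$. For $i=1,2$ and $0\leq m\leq q$ let
$$O_i^m(s)=\int_0^se^{-(s-r)}dZ^m_{i,r}.$$
The supremum of $|O_i^m|$ on $[k,k+1]$ is at most $C\sum_{j\leq k}e^{j-k}\|\bZ_j^m\|_\alpha$, so each of its moments is bounded in $k$. Consequently
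\begin{equation}\label{ou}
\PP\Big(\max_{i,m}\sup_{s\leq t}|O^m_i(s)|\leq K/4\Big)\longrightarrow1 .
\end{equation}

The first coordinate of both solutions is $O_1^q$. We estimate the probability of
$$E_1=\{O_1^q(s)\geq2K\mbox{ for all }s\in[1,t]\}.$$
Let $\Lambda=2^{q+2}K$ and $h(s)=\Lambda\psi(s/t)$, where $\psi\in C_c^\infty(\R)$ equals $1$ on $[-1,2]$. By (\ref{spec}), the squared Cameron-Martin norm of $h$ is
$$C\int|\hat h(\lambda)|^2|\lambda|^{1-\gamma}d\lambda=C\Lambda^2t^\gamma .$$
By (\ref{shift}), adding $h$ to the first coordinate of $\eta$ replaces $O_1^q$ on $[0,t]$ by $\sum_j\binom qj\Lambda^jO_1^{q-j}$. For $s\geq1$ we have $O_1^0(s)\geq\frac12$. On the event in (\ref{ou}) the sum is thus at least $\Lambda^q/2-2^q\Lambda^{q-1}K\geq2K$ on $[1,t]$. So the shifted noise realizes $E_1$ with probability at least $\frac12$ for large $t$. The Cameron-Martin formula and the Cauchy-Schwarz inequality give
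\begin{equation}\label{cm}
\PP(E_1)\geq\tfrac14\exp(-Ct^{\gamma+2\varepsilon}).
\end{equation}

We turn to the second coordinate. Put $l_0(s)=ae^{-s}$ for $s\leq1$ and $l_0(s)=ae^{-1}e^{(s-1)/2}$ for $s\geq1$. By the moment bounds we can fix $a$, independently of $\varepsilon$, so that $|O_2^q|\leq l_0/4$ on $[0,\infty)$ with probability at least $\frac34$. Let $l=\min(l_0,K)$. For large $t$ we have $K\geq a$, and by (\ref{ou}) the event
$$E_2=\{|O_2^q|\leq l/4\mbox{ on }[0,t]\}$$
has probability at least $\frac12$. It is independent of $E_1$.

The paths $V^\pm=X_2^\pm-O_2^q$ start from $\pm a$ and solve the same scalar equation
$$V'=-V+\max\Big(-(O_1^q)^+,\ \min\big(2(V+O^q_2),(O_1^q)^+\big)\Big).$$
In particular $V^-\leq V^+$ always. On $E_1\cap E_2$, the right side evaluated at $V=l$ is at least $-l$ on $[0,1]$ and at least $l/2$ on $[1,t]$. So $l$ is a subsolution, and in the same way $-l$ is a supersolution. It follows that $V^+\geq l$ and $V^-\leq-l$ on $[0,t]$, whence $X^-_{2,t}<0<X^+_{2,t}$. Therefore
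$$\PP(X^+_{2,t}>0)-\PP(X^-_{2,t}>0)=\PP(X^-_{2,t}\leq0<X^+_{2,t})\geq\tfrac12\PP(E_1).$$
Since $\varepsilon$ is arbitrary, (\ref{cm}) completes the proof. \qed

\begin{remark}
Multiplicative noise with $H<\frac12$, which requires rough paths as in \cite{DPT}, and the hypoelliptic equations of \cite{HP} are not covered by the results above.
\end{remark}

\begin{thebibliography}{99}
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris (2015): Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. {\em Adv. Math.} 280.
\bibitem{CKM} P. Cheridito, H. Kawaguchi and M. Maejima (2003): Fractional Ornstein-Uhlenbeck processes. {\em Electron. J. Probab.} 8.
\bibitem{CF} K. Chouk and P. Friz (2018): Support theorem for a singular SPDE: the case of gPAM. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 54.
\bibitem{DPT} A. Deya, F. Panloup and S. Tindel (2019): Rate of convergence to equilibrium of fractional driven stochastic differential equations with rough multiplicative noise. {\em Ann. Probab.} 47.
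\bibitem{DM} R.L. Dobrushin and P. Major (1979): Non-central limit theorems for non-linear functionals of Gaussian fields. {\em Z. Wahrsch. verw. Gebiete} 50.
\bibitem{FF} N. Feldheim and O. Feldheim (2015): Long gaps between sign-changes of Gaussian stationary processes. {\em Int. Math. Res. Not.}
\bibitem{FP} J. Fontbona and F. Panloup (2017): Rate of convergence to equilibrium of fractional driven stochastic differential equations with some multiplicative noise. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 53.
\bibitem{FV} P. Friz and N. Victoir (2010): {\em Multidimensional Stochastic Processes as Rough Paths.} Cambridge University Press.
\bibitem{Ha} M. Hairer (2005): Ergodicity of stochastic differential equations driven by fractional Brownian motion. {\em Ann. Probab.} 33.
\bibitem{HO} M. Hairer and A. Ohashi (2007): Ergodic theory for SDEs with extrinsic memory. {\em Ann. Probab.} 35.
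\bibitem{HP} M. Hairer and N. Pillai (2011): Ergodicity of hypoelliptic SDEs driven by fractional Brownian motion. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 47.
\bibitem{KLS} A. Klein, L. Landau and D. Shucker (1982): Decoupling inequalities for stationary Gaussian processes. {\em Ann. Probab.} 10.
\bibitem{LS} X.-M. Li and J. Sieber (2022): Slow-fast systems with fractional environment and dynamics. {\em Ann. Appl. Probab.} 32.
\bibitem{LR} A. Lovas and M. R\'asonyi (2021): Markov chains in random environment with applications in queuing theory and machine learning. {\em Stochastic Process. Appl.} 137.
\bibitem{MT} M. Maejima and C.A. Tudor (2007): Wiener integrals with respect to the Hermite process and a non-central limit theorem. {\em Stoch. Anal. Appl.} 25.
\bibitem{NR} D. Nualart and A. R\u{a}\c{s}canu (2002): Differential equations driven by fractional Brownian motion. {\em Collect. Math.} 53.
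\bibitem{PR} F. Panloup and A. Richard (2020): Sub-exponential convergence to equilibrium for Gaussian driven stochastic differential equations with semi-contractive drift. {\em Electron. J. Probab.} 25.
\bibitem{PT} V. Pipiras and M.S. Taqqu (2010): Regularization and integral representations of Hermite processes. {\em Statist. Probab. Lett.} 80.
\bibitem{Sh} A. Shirikyan (2017): Controllability implies mixing I. Convergence in the total variation metric. {\em Russian Math. Surveys} 72.
\bibitem{Ta} M.S. Taqqu (1979): Convergence of integrated processes of arbitrary Hermite rank. {\em Z. Wahrsch. verw. Gebiete} 50.
\bibitem{TW} P. Tsatsoulis and H. Weber (2018): Spectral gap for the stochastic quantization equation on the 2-dimensional torus. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 54.
\bibitem{Tu} C.A. Tudor (2008): Analysis of the Rosenblatt process. {\em ESAIM Probab. Stat.} 12.
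\end{thebibliography}

\end{document}
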